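\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\bE{\mathbb E}
\def\bI{\mathbb I}
\def\bR{\mathbb R}
\def\Ecal{\mathcal E}
\def\Rcal{\mathcal R}
\def\eps{\varepsilon}
\def\clip{{\rm clip}}
\def\Var{{\rm Var}}

\title{\bf Learning a Linear Optimal Treatment Regime in Quasi-polynomial Time without Modelling the Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Precision medicine asks which treatment to give to whom. Classification-based methods, such as the augmented outcome-weighted learning (AOL) of Zhou and Kosorok (2017), rest on the hope that a simple optimal regime can be found quickly even when the treatment contrast is complicated. We study this hope for linear regimes. We assume that the optimal regime is linear and that the $p$ covariates have an unknown log-concave density. The contrast is otherwise arbitrary, and there is no margin condition. In this model linear AOL can converge to the wrong regime, and earlier bounds on the time needed to reach regret $\eps$ are exponential in $p$ or in a power of $1/\eps$. We give a method that reaches regret $\eps$ with sample size and running time $\exp\{\log^{O(1)}(p/\eps)\}$. For Gaussian covariates the running time is $(p/\eps)^{O(\log(1/\eps))}$, which matches a known statistical query lower bound in high dimensions. The method is doubly robust. In the language of learning theory, halfspaces with general Massart noise are learnable to optimal error in quasi-polynomial time under every log-concave distribution.
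\end{abstract}

\section{Introduction}

Patients with the same disease often respond differently to the same treatment, and precision medicine tries to use these differences. Let $X\in\bR^p$ be a patient's covariates, $A\in\{+1,-1\}$ the treatment, and $R$ the outcome, with large values preferred. A regime maps covariates to treatments. Write $\mu_a(x)=\bE(R\mid X=x,A=a)$. The optimal regime is the sign of the contrast
\[
\delta(x)=\mu_{+1}(x)-\mu_{-1}(x).
\]

Regression-based approaches estimate $\delta$ and then take its sign (Qian and Murphy, 2011). They need a model for the whole function, although only its sign matters. Classification-based approaches aim at the sign itself. They include outcome weighted learning (Zhao et al., 2012), residual weighted learning (Zhou et al., 2017) and augmented outcome-weighted learning, or AOL (Zhou and Kosorok, 2017); see Wang (2026) for recent theory. Zhou and Kosorok motivate AOL with a nonlinear contrast whose decision boundary is nearly a hyperplane. They seek a method that exploits the simple boundary, is doubly robust, and has a computational guarantee.

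These aims are hard to meet together. Maximizing an estimated value over linear regimes gives regret of order $\sqrt{p/n}$ (Zhang et al., 2012; Kitagawa and Tetenov, 2018; Athey and Wager, 2021), but exact search takes time exponential in $p$. A convex surrogate is fast, but its linear minimizer need not be the optimal linear regime. This leaves a basic question. \emph{If we know only that the optimal regime is linear, how much computation is needed to find it?}

The question is also studied in learning theory. The strongest result known to us is due to Diakonikolas et al.\ (2022) and is restricted to Gaussian covariates. They reach regret $\eps$ in time $p^{O(\log(1/\eps))}2^{{\rm poly}(1/\eps)}$. They also show that statistical query algorithms have complexity $p^{\Omega(\log(1/\eps))}$. For $\eps=1/p$ the upper bound is exponential and the lower bound is quasi-polynomial. For other log-concave distributions, the available guarantee comes from polynomial regression (Kalai et al., 2008), where the exponent of $p$ grows at least as a power of $1/\eps$.

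In this article we show that quasi-polynomial time suffices. For every log-concave covariate distribution, regret $\eps$ is attained in time $\exp\{\log^{O(1)}(p/\eps)\}$. This covers Gaussian covariates and uniform distributions on arbitrary convex bodies, and the distribution need not be known. For Gaussian covariates we obtain $(p/\eps)^{O(\log(1/\eps))}$. When $p\ge1/\eps$, this exponent has the same order as the lower bound.

The main observation is that, near the boundary of a wrong rule, the patients who benefit from treatment are missing from one tail of a certain linear projection. We show that the direction of this projection can be recovered, with a substantial correlation, from moments of low order.

Section 2.1 reviews AOL and states the model. Sections 2.2 and 2.3 describe the method, and Section 2.4 relates it to earlier work on noisy halfspaces. Section 2.5 contains the theory, and Section 3 discusses its limits. Proofs are in the Appendix.

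\section{Method}

\subsection{Review of augmented outcome-weighted learning}

We observe independent copies of $(X,A,R)$ with $|R|\le1$. We make the usual assumptions of consistency and no unmeasured confounders. The propensity score satisfies $\pi(a,x)=\Pr(A=a\mid X=x)\ge\kappa$ for a known $\kappa>0$.

For an affine function $h(x)=b+v^Tx$, let $\|h\|^2=b^2+|v|^2$. Let $d_h(x)=1$ if $h(x)>0$, and $d_h(x)=-1$ otherwise. The regret, or excess risk, of this linear regime is
\[
\Delta\Rcal(h)=\bE\big[|\delta(X)|\,\bI\{\delta(X)d_h(X)<0\}\big].
\]
Our only structural assumption on the outcome is that some linear regime is optimal:
\begin{equation}\label{eq:model}
\delta(x)h^*(x)\ge0\ \text{ for all }x,\ \text{ for some nonzero affine function }h^*.
\end{equation}
The function $|\delta|$ may be discontinuous and may vanish on large sets.

Let $\hat\pi(a,x)\ge\kappa$ and $\hat\mu_a(x)\in[-1,1]$ be working models that are fixed or fitted on separate data, with $\hat\pi(+1,x)+\hat\pi(-1,x)=1$. AOL uses the weighted counterfactual residual
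\[
\Gamma=\frac{A\{R-\hat g(X)\}}{\hat\pi(A,X)},\qquad
\hat g(x)=\hat\pi(-1,x)\hat\mu_{+1}(x)+\hat\pi(+1,x)\hat\mu_{-1}(x).
\]
We have $|\Gamma|\le2/\kappa$, and direct calculation gives
\begin{equation}\label{eq:dr}
\bE(\Gamma\mid X=x)-\delta(x)=\{\pi(+1,x)-\hat\pi(+1,x)\}\sum_{a=\pm1}\frac{\mu_a(x)-\hat\mu_a(x)}{\hat\pi(a,x)}.
\end{equation}
Thus $\Gamma$ is conditionally unbiased for $\delta$ if either working model is correct.

Linear AOL minimizes a penalized sample version of $\bE[|\Gamma|\,\phi\{{\rm sign}(\Gamma)h(X)\}]$. The loss $\phi$ is convex and equals $(1-u)^2/4$ on $[-1,1]$. This can fail under \eqref{eq:model}. Let $X$ be uniform on $[-1,1]^2$, let $\pi=1/2$, and let $R\in\{\pm1\}$ have mean $\mu_a=a\delta/2$, where
\[
\delta(x)=x_1+|x_1|x_2 .
\]
The optimal regime is ${\rm sign}(x_1)$. With correct working models, $\Gamma=2AR$. The least squares projection of $\delta/2$ on affine functions is $(2x_1+x_2)/4$. It takes values inside $(-1,1)$, so it is a strict local minimizer of the convex AOL risk, and hence the unique minimizer. Its regret is $1/192$.

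\subsection{Band search}

For each subject, draw a label $Y\in\{\pm1\}$ with conditional mean $\kappa\Gamma/2$. Put
\[
m(x)=\bE(Y\mid X=x),\qquad
\Ecal(h)=\bE\big[|m(X)|\,\bI\{m(X)d_h(X)<0\}\big].
\]
If either working model is correct, then $m=\kappa\delta/2$ and $\Ecal=\kappa\Delta\Rcal/2$. We describe the method for the target $\Ecal\le\eps$, where $0<\eps\le1/2$. For regret $\eps$ it is run with $\kappa\eps/2$ in place of $\eps$.

We first center and whiten the covariates on a preliminary sample. Call $X$ \emph{standardized} if $|\bE X|\le1/2$ and $I/2\preceq{\rm Cov}(X)\preceq2I$. We scale $h^*$ so that $\|h^*\|=1$ in these coordinates. The letters $C$ and $c$ denote positive absolute constants that may change from line to line.

Fix $B\ge16$ such that
\begin{equation}\label{eq:B}
\Pr(|w^TX|>B/16)\le\eps/4\quad\text{for all unit vectors }w.
\end{equation}
Let $\eta=c_1\eps^2$, where $c_1$ is the small absolute constant fixed in the proof of Lemma~\ref{lem:band}. A function $f:\bR^p\to[-1,1]$ is \emph{one-sided along} a unit vector $w$ if
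\begin{enumerate}
\item[(i)] $f(x)\le0$ when $w^Tx<-B$, and $f(x)\ge0$ when $w^Tx>B$;
\item[(ii)] $\bE\{f(X)h^\circ(X)\}\ge\eta$ for some affine $h^\circ$ with $\|h^\circ\|=1$.
\end{enumerate}
Condition (ii) prevents the positive and negative parts of $f$ from cancelling.

A \emph{direction search} receives a band $\{|h|\le s\}$ and returns a unit vector $\hat w$. It has \emph{quality} $(\varrho,\beta)$ if $\Pr(w^T\hat w\ge\varrho)\ge\beta$ whenever $f=m\,\bI(|h|\le s)$ is one-sided along $w$. Given such a search, put $\alpha=\varrho/4$ and $r_k=(1-\alpha^2)^{k/2}$. Let $J$ be the first index with $r_J\le c\eps^2$, for a small $c$. \emph{Band search} has three steps.
\begin{enumerate}
\item Set $h_0=0$. For $k=0,\dots,J-1$, apply the direction search to the band $\{|h_k|\le Br_k/8\}$. Choose $h_{k+1}$ uniformly at random from
\[
h_k,\qquad h_k+\alpha r_k,\qquad h_k-\alpha r_k,\qquad h_k+\alpha r_k\,\hat w^Tx .
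\]
\item Repeat Step 1 independently $\lceil5(4/\beta)^J\rceil$ times, keeping all iterates.
\item Return the iterate $\hat h$ that maximizes the average of $Yd_h(X)$ over $Cp/\eps^2$ new subjects.
\end{enumerate}
The number of repetitions is exponential in $J$, and $J=O\{\varrho^{-2}\log(1/\eps)\}$. It is therefore essential that $1/\varrho$ be at most polylogarithmic. The success probability $\beta$ may be much smaller.

\subsection{Implementation of the direction search}

In both searches, a zero vector or tensor is normalized to an arbitrary unit one.

\subsubsection{Log-concave covariates}\label{sec:lc}

Let $L=\lceil\log(p/\eps)\rceil+L_0$, where $L_0$ is a large absolute integer. Put $B=L^2$ and $K=L^{18}$. The Appell polynomials of $X$ are the symmetric tensors $a_j(x)$, of order $j$, defined near $\theta=0$ by
\begin{equation}\label{eq:appell}
\frac{\exp(\theta^Tx)}{\bE\exp(\theta^TX)}=\sum_{j\ge0}\langle a_j(x),\theta^{\otimes j}\rangle .
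\end{equation}
For a function $F$, define
\[
S_j(F)=\bE\{F(X)a_j(X)\},\qquad D_j=\bE\{X\otimes a_j(X)\}.
\]
Tensor norms are Frobenius norms. For a known weight $W$, the quantities $a_j$, $S_j(fW)$ and $D_j$ are functions of moments of $(X,Y)$. Hats denote the plug-in estimates of Lemma~\ref{lem:plugin}, computed on a new batch of subjects at each step. Write $\clip(u)=\max\{-1,\min(1,u)\}$.
\begin{enumerate}
\item \emph{Reweighting.} Set $W=1$ and draw $k$ uniformly from $\{0,\dots,3L\}$. Do the following $k$ times. Draw $j$ uniformly from $\{1,\dots,K\}$, let $\hat Q(x)=\langle\hat S_j(fW),\hat a_j(x)\rangle/\|\hat S_j(fW)\|$, and replace $W$ by
\[
W'=\tfrac12\,W\big[1+\clip\{(16/L^4)^j\hat Q\}\big].
\]
\item \emph{Choice of a tensor.} Draw $j$ uniformly from $\{1,\dots,K\}$. By a fair coin, let $S$ be $\hat S_j(fW)$ or $\hat D_j$.
\item \emph{Contraction.} If $S$ has order $k$, draw $l$ uniformly from $\{0,\dots,k-1\}$. Contract the first $l$ modes of $S$ with independent standard normal vectors. Contract the last $k-l-1$ modes with an array of independent standard normal entries, which is a scalar if $l=k-1$. Normalize the resulting vector to obtain $\hat w$.
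\end{enumerate}

\subsubsection{Gaussian covariates}\label{sec:gauss}

Suppose $X\sim N(0,I)$. Put $\ell=\log(1/\eps)$ and $B=16\{2\log(8/\eps)\}^{1/2}$. Let $K=\lceil C'\ell\rceil$ and $N=\lceil pe^{C'\ell}\rceil$, where $C'$ is a large absolute constant. Let ${\rm He}_\nu$ be the orthonormal Hermite polynomials. All calls to this search use the same sample.
\begin{enumerate}
\item Let $\hat f_\nu$ be the sample average of $Y\,\bI\{|h(X)|\le s\}\,{\rm He}_\nu(X)$, and put $\hat F=\sum_{|\nu|\le K}2^{-|\nu|}\hat f_\nu{\rm He}_\nu$.
\item Draw a random sign $\sigma$, and put $\hat H=\min\{1,(\sigma\hat F-\eta^2/16)_+\}$.
\item Draw independent $N(0,I)$ vectors $G,Z_1,\dots,Z_N$. Compute
\[
\hat u=\frac1N\sum_{i=1}^NZ_i\,\hat H\Big(\frac{G+Z_i}{\sqrt2}\Big),
\]
and return $\hat w=\sigma\hat u/|\hat u|$.
\end{enumerate}

\subsection{Connection to learning halfspaces with noise}

The condition $mh^*\ge0$ says that $Y$ is a halfspace label, flipped with an arbitrary probability of at most $1/2$ that depends on $X$. This is called general Massart noise. It is also the binary choice model behind the maximum score estimator of Manski (1975). The quantity $\Ecal(h)$ is the excess misclassification probability.

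The failure of convex surrogates under such noise is known (Awasthi et al., 2015; Diakonikolas, Gouleakis and Tzamos, 2019). Polynomial-time algorithms exist for hyperplanes through the mean of a log-concave distribution when $|m|$ is bounded below (Diakonikolas et al., 2020a) or satisfies a margin condition (Diakonikolas et al., 2021). We make none of these restrictions.

The closest work is Diakonikolas et al.\ (2022). They also restrict the data to bands and improve a hyperplane by random steps. Their steps have correlation only ${\rm poly}(\eps)$ with the required correction, which leads to the factor $2^{{\rm poly}(1/\eps)}$. Our steps have constant correlation for Gaussian covariates and inverse polylogarithmic correlation in general.

Several of our tools come from earlier work. Localization to a band goes back at least to Awasthi, Balcan and Long (2017). Chebyshev polynomials were used to detect label errors on a half-line by Diakonikolas et al.\ (2020b). Liu and Li (2022) bounded Appell-type polynomials through a Poincar\'e inequality. Random contraction is a standard device in tensor decomposition (Barak, Kelner and Steurer, 2015). The reweighting step is a form of boosting. Lemma~\ref{lem:short} is a quantitative relative of the theorem of Marcinkiewicz (1939).

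\subsection{Theoretical properties}

\subsubsection{From excess risk to a one-sided function}

In this subsection and the next, $X$ is standardized and log-concave, and $mh^*\ge0$ with $\|h^*\|=1$.

\begin{lemma}\label{lem:band}
Write $h^*(x)-h(x)=b+v^Tx$. Suppose that $\|h^*-h\|\le r$, $|v|\ge r/4$ and $\Ecal(h)>\eps/2$. Then $f=m\,\bI(|h|\le Br/8)$ is one-sided along $v/|v|$.
\end{lemma}

Thus a rule with large excess risk reveals, through its band, the direction in which it should move.

\begin{proposition}\label{prop:loop}
Suppose that every call to the direction search has quality $(\varrho,\beta)$, conditionally on the earlier calls. Then $\Pr\{\Ecal(\hat h)\le\eps\}\ge0.98$.
\end{proposition}

\subsubsection{Recovering the direction}

\begin{proposition}\label{prop:lc}
The search in Section~\ref{sec:lc} has quality $\big(L^{-42}/16,\ \exp(-L^{103})\big)$. It uses at most $\exp(L^C)$ subjects and arithmetic operations.
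\end{proposition}

The proof considers the tail of $w^TX$ from which one sign of $f$ is missing. If that tail has enough mass, the absence shows up in some $S_j(fW)$. If it does not, then $w^TX$ is far from Gaussian, and this shows up in some $D_j$. In both cases one of the tensors is aligned with a tensor power of $w$.

\begin{proposition}\label{prop:gauss}
Let $X\sim N(0,I)$, and let the sample have size $\lceil(2p)^{C\ell}\rceil$. With probability at least $0.99$, the sample is such that, for all bands simultaneously, the search in Section~\ref{sec:gauss} has quality $(c,e^{-C\ell})$. Each call uses at most $(2p)^{C\ell}$ operations.
\end{proposition}

\subsubsection{Complexity of learning the optimal regime}

We count real arithmetic operations, random draws and evaluations of the working models at unit cost. The constant $C_\kappa$ depends only on $\kappa$.

\begin{theorem}\label{thm:lc}
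Assume \eqref{eq:model}, and let $X$ have any log-concave density on $\bR^p$. Suppose that $\hat\pi=\pi$, or that $\hat\mu_a=\mu_a$ for both $a$. For $0<\eps\le1/2$, band search returns a linear regime with $\Delta\Rcal(\hat h)\le\eps$ with probability at least $0.9$. The numbers of subjects and operations are at most
\[
\exp\big[\{\log(3p/\eps)\}^{C_\kappa}\big].
\]
\end{theorem}

\begin{theorem}\label{thm:gauss}
Suppose in addition that $X$ is Gaussian, with unknown mean and covariance. Then the same conclusion holds with at most $(2p)^{C_\kappa\log(1/\eps)}$ subjects and $(p/\eps)^{C_\kappa\log(1/\eps)}$ operations.
\end{theorem}

The proofs use the data only through $(X,Y)$. Both theorems therefore hold, with absolute constants and with $\Ecal$ in place of $\Delta\Rcal$, for every halfspace with general Massart noise. Conversely, any such classification problem is a randomized trial with $R=AY$ and $\delta=2m$. Hence the statistical query lower bound of Diakonikolas et al.\ (2022) applies to treatment regimes. It concerns that class of algorithms only, and we do not use it in any proof.

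Neither the linear boundary nor the working models need to be exactly correct.

\begin{corollary}\label{cor:robust}
Let $X$ be as in Theorem~\ref{thm:lc} or \ref{thm:gauss}, and let $n$ be the number of subjects used there. In place of \eqref{eq:model} and a correct working model, suppose that some linear regime has regret at most $\xi$, and that
\[
\kappa^{-1}\|\hat\pi(+1,\cdot)-\pi(+1,\cdot)\|_2\sum_{a=\pm1}\|\hat\mu_a-\mu_a\|_2\le\xi ,
\]
with norms in $L_2(X)$. If $\xi\le1/(3n)$, then $\Delta\Rcal(\hat h)\le\eps+\xi$ with probability at least $0.8$.
\end{corollary}

In an observational study, any polynomial rate for the product of the two errors is therefore enough. The sample used to fit the working models then has size polynomial in $n$.

\section{Discussion}

We have shown that a linear optimal regime can be learned in quasi-polynomial time without a model for the contrast. This supports the principle behind classification-based methods, since the contrast itself cannot be estimated at any uniform rate in our model. The guarantee is not delivered by linear AOL, although the counterfactual residual of AOL supplies the double robustness.

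The results concern computational complexity, and we have not implemented the method. Our proof of Theorem~\ref{thm:lc} gives an exponent of about 200, which we have not tried to reduce. That theorem improves on polynomial regression once $1/\eps$ exceeds a power of $\log p$. For fixed $\eps$, polynomial regression is polynomial in $p$ and our general bound is not. Whether the exponent in Theorem~\ref{thm:gauss} holds for all log-concave distributions remains open.

Some assumption on the covariates appears necessary, in view of the distribution-free lower bounds of Diakonikolas and Kane (2022). Log-concavity excludes discrete covariates, and it would be useful to allow many of them. The argument also relies on the boundary being a hyperplane, because this is what leaves a tail empty. Sparse regimes and nonlinear boundaries need further work.

\appendix
\bigskip
\noindent\textbf{\LARGE APPENDIX}

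\medskip
\noindent Appendix A collects facts about log-concave distributions and polynomials. Appendix B proves the results of Section 2.5. Inequalities between powers of $L$ use that $L_0$ is large.

\section{Polynomials of log-concave covariates}

Throughout this appendix, $X$ is standardized and log-concave. Each $U=w^TX$ with $|w|=1$ then has a log-concave density and a log-concave distribution function. We use four known results.
\begin{enumerate}
\item[(F1)] For smooth $g$, $\Var\,g(X)\le C\log(p+1)\,\bE|\nabla g(X)|^2$ (Klartag, 2023).
\item[(F2)] If $Q$ is a polynomial of degree at most $j\ge1$, then $\Pr\{|Q(X)|>(Cs)^j\|Q\|_2\}\le e^{-s}$ for $s\ge1$. If $Q$ is affine and nonzero, then $\Pr\{|Q(X)|\le s\|Q\|_2\}\le Cs$ for $s>0$ (Carbery and Wright, 2001; Nazarov, Sodin and Volberg, 2003).
\item[(F3)] For a polynomial $q$ of degree at most $k$ on an interval $I$, Markov's inequality gives $\sup_I|q'|\le2k^2|I|^{-1}\sup_I|q|$. Also $\int_I|q'|\le Ck^2|I|^{-1}\int_I|q|$ (Hille, Szeg\H{o} and Tamarkin, 1937).
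\item[(F4)] Let $\mathbb P_n$ and $\mathbb P$ denote sample and population means. If $\mathcal C$ is a class of sets with VC dimension $O(p)$, then $\bE\sup_{E\in\mathcal C}|(\mathbb P_n-\mathbb P)(g\bI_E)|\le C\|g\|_2\sqrt{p/n}$ (van der Vaart and Wellner, 1996, Theorems 2.6.7 and 2.14.1).
\end{enumerate}
By (F2), $\bE e^{c_0|U|}\le C$ for an absolute constant $c_0\in(0,1)$, and $B=L^2$ satisfies \eqref{eq:B}. Standardization gives $c\|h\|\le\|h\|_2\le C\|h\|$ for affine $h$.

By \eqref{eq:appell}, $a_0=1$ and $\bE a_j(X)=0$ for $j\ge1$. For symmetric $S$ we also have $\partial_i\langle S,a_j\rangle=\langle S(e_i,\cdot),a_{j-1}\rangle$. The constant in (F1) is at most $L^2$. Induction on $j$ gives the first inequality below, and duality gives the second:
\begin{equation}\label{eq:bessel}
\|\langle S,a_j\rangle\|_2\le L^j\|S\|,\qquad\|S_j(F)\|\le L^j\|F\|_2 .
\end{equation}
The first holds for nonsymmetric $S$ as well, by symmetrization. Applying the second to the coordinates of $X$ gives $\|D_j\|\le\sqrt{3p}\,L^j$.

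The function $\langle a_j(x),w^{\otimes j}\rangle$ depends only on $w^Tx$. Call it $b_j(w^Tx)$. Then $b_j'=b_{j-1}$, and $\bE b_j(U)=0$ for $j\ge1$. Hence every univariate polynomial satisfies
\begin{equation}\label{eq:expand}
q=\sum_{j\ge0}\bE\{q^{(j)}(U)\}\,b_j ,
\end{equation}
because all derivatives of the two sides have the same means.

\begin{lemma}[A long tail]\label{lem:long}
Let $F$ be a random variable with $|F|\le1$, $F\le0$ on $\{U<-L^2\}$, and $\lambda=\bE F\ge e^{-3L}$. If $\Pr(U\le-L^2-1)\ge\exp(-L^8)$, then $|\bE\{Fb_j(U)\}|\ge\lambda L^{-37j}$ for some $1\le j\le K$.
\end{lemma}

\begin{proof}
We first show that, for polynomials $q$ of degree at most $K$,
\begin{equation}\label{eq:markov}
\bE|q'(U)|\le CK^2\,\bE|q(U)| .
\end{equation}
Let $\omega$ be the maximum of the density of $U$, and let $I_s$ be the interval on which the density exceeds $s$. Put $l=|I_{\omega/2}|$, so that $\omega\le2/l$. By log-concavity, the density is at most $\omega2^{-y/l}$ at distance $y\ge l$ from the mode. Thus $1/2\le\Var\,U\le Cl^2$, and $l\ge c$. The intervals $I_s$ decrease in $s$, so (F3) gives
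\[
\bE|q'(U)|=\int_0^\omega\!\!\int_{I_s}|q'|\,du\,ds
\le2\int_0^{\omega/2}\!\!\int_{I_s}|q'|\,du\,ds\le CK^2\,\bE|q(U)| .
\]

Let $k=L^{17}$, $\Delta=8k/c_0$ and $y=u+L^2$. Put $q_0(u)=T_k(1-2y/\Delta)^2$, where $T_k$ is the Chebyshev polynomial. For $y\ge0$,
\[
q_0(u)\le\max\{1,(4y/\Delta)^{2k}\}\le e^{c_0y}.
\]
For $y\le-1$,
\[
q_0(u)\ge\tfrac14(1+2/\sqrt\Delta)^{2k}\ge\tfrac14\exp(cL^{17/2}).
\]
Therefore $\bE\{q_0(U)\bI(U\ge-L^2)\}\le Ce^{L^2}$, while $\bE q_0(U)\ge\frac14\exp(cL^{17/2}-L^8)$.

The polynomial $q=q_0/\bE q_0(U)$ is nonnegative and has degree at most $K$. It satisfies
\[
\bE\{Fq(U)\}\le\bE\{q(U)\bI(U\ge-L^2)\}\le\lambda/4 .
\]
If the conclusion were false, \eqref{eq:expand} and \eqref{eq:markov} would give
\[
\bE\{Fq(U)\}\ge\lambda-\lambda\sum_{j\ge1}(CK^2L^{-37})^j\ge\lambda/2,
\]
which is a contradiction.
\end{proof}

\begin{lemma}[A short tail]\label{lem:short}
If $\Pr(U\le-L^2-1)<\exp(-L^8)$, then $|\bE\{Ub_j(U)\}|>(4L^5)^{-j}$ for some $L\le j\le K$.
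\end{lemma}

\begin{proof}
Put $\gamma_j=\bE\{Ub_j(U)\}$, and suppose that the conclusion is false. By \eqref{eq:bessel}, $|\gamma_j|\le2L^j$ for all $j$. Let $M(z)=\bE e^{zU}$. By \eqref{eq:appell}, the $\gamma_j$ are the Taylor coefficients of $M'/M$ at zero. In particular, $\gamma_1=\Var\,U\ge1/2$. Define
\[
P(z)=\sum_{j\le K}\gamma_jz^j,\qquad G(z)=M'(z)-P(z)M(z).
\]
Then $G$ vanishes to order $K+1$ at zero.

Chebyshev's inequality gives $\Pr(U\le3)\ge1/2$. The distribution function is log-concave, so for $s\ge0$,
\[
\Pr(U\le-L^2-1-s)\le\exp\Big(-s\,\frac{L^8-1}{L^2+4}\Big)\le\exp(-4L^5s).
\]
It follows that $\bE\exp\{3L^5\max(-U,0)\}\le\exp(4L^7)$. Consider the disc with center $-L^5$ and radius $L^5+c_0/2$. The function $M$ is analytic near this disc, and $|M|+|M'|\le\exp(CL^7)$ on it. On the disc we also have $|z|\le3L^5$, so the bounds on $\gamma_j$ give $|P|\le\exp(L^2)$. Hence $|G|\le\exp(CL^7)$ there.

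Rescale the disc to the unit disc. The origin moves to $\zeta_0=L^5/(L^5+c_0/2)$, and $[-L^5,0]$ moves to $[0,\zeta_0]$. On that segment the Blaschke factor $(\zeta-\zeta_0)/(1-\zeta_0\zeta)$ has modulus at most $\zeta_0$. Divide $G$ by the $(K+1)$th power of this factor and apply the maximum principle. For $z\in[-L^5,0]$ we obtain
\[
|G(z)|\le\exp(CL^7-cK/L^5)\le\exp(-L^5)\le M(z),
\]
where the last step is Jensen's inequality. Thus $|P-\Lambda'|\le1$ on $[-L^5,0]$, with $\Lambda=\log M$.

The function $\Lambda$ is convex. On the same segment,
\[
\tfrac12\ge\Lambda'(0)\ge\Lambda'(z)\ge-\frac{\Lambda(-2L^5)-\Lambda(-L^5)}{L^5}\ge-CL^2 .
\]
The terms of $P$ with $j\ge L$ sum to at most one in absolute value there. So $\sum_{j<L}\gamma_jz^j$ is bounded by $CL^2$ on an interval of length $L^5$ with endpoint zero. By (F3), $\gamma_1\le2L^2\cdot CL^2/L^5<1/2$, which is a contradiction.
\end{proof}

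\begin{lemma}[Plug-in estimates]\label{lem:plugin}
Fix a band, the corresponding $f$, and a weight $W$ with values in $[0,1]$. From $\exp(L^C)$ subjects, one can compute estimates such that, with probability at least $1/2$, for all $j\le K$,
\[
\|\hat S_j(fW)-S_j(fW)\|,\quad\|\hat D_j-D_j\|,\quad\bE_X\|\hat a_j(X)-a_j(X)\|
\]
are at most $\tau=\exp(-L^{20})$. This takes $\exp(L^C)$ operations and evaluations of $W$.
\end{lemma}

\begin{proof}
Let $M_i=\bE X^{\otimes i}/i!$. Inverting the denominator in \eqref{eq:appell} shows that $a_j(x)$ is the symmetrization of
\[
\sum(-1)^kM_{i_1}\otimes\cdots\otimes M_{i_k}\otimes x^{\otimes i_0}/i_0! .
\]
The sum is over $k\ge0$, $i_0\ge0$ and $i_1,\dots,i_k\ge1$ with $i_0+\cdots+i_k=j$. It has $2^j$ terms. Each target is therefore a sum of $2^j$ products of at most $j+1$ moment tensors. These tensors have the form $\bE X^{\otimes i}$ or $\bE[Y\bI\{|h(X)|\le s\}W(X)X^{\otimes i}]$, with $i\le K+1$. Replace each by its sample average.

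Applying (F2) to $|X|^2$ gives $\bE|X|^i\le(C\sqrt p)^ii!$. Thus each moment tensor has norm at most $\exp(L^C)$, and its average over $n$ subjects has mean squared error at most $\exp(L^C)/n$. Errors of size at most one are amplified by at most $\exp(L^C)$ in the sums of products. Markov's inequality proves the error bound. Each tensor has at most $p^{K+1}$ entries, and each symmetrization has at most $K!$ terms, which gives the cost.
\end{proof}

\section{Proofs}

\noindent\textbf{Proof of Lemma \ref{lem:band}}
\begin{proof}
Put $w=v/|v|$. If $f(x)>0$, then $h^*(x)\ge0$ and $h(x)\le Br/8$. Hence $|v|\,w^Tx\ge-Br/8-r\ge-Br/4$, which implies $w^Tx\ge-B$. In the same way, $f(x)<0$ implies $w^Tx\le B$. This proves (i).

Where $md_h<0$, we have $hh^*\le0$, and so
\begin{equation}\label{eq:disagree}
\max(|h|,|h^*|)\le|h^*-h| .
\end{equation}
Now $|h^*(X)-h(X)|\le r(1+|w^TX|)$. By \eqref{eq:B}, this is at most $Br/8$ outside an event of probability $\eps/4$. Therefore $\bE|f(X)|\ge\Ecal(h)-\eps/4\ge\eps/4$. By (F2), $\Pr\{|h^*(X)|\le c\eps\}\le\eps/8$. It follows that
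\[
\bE\{f(X)h^*(X)\}=\bE|f(X)h^*(X)|\ge c\eps^2/8 .
\]
This proves (ii) and fixes $c_1$.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:loop}}
\begin{proof}
Initially $\|h^*-h_0\|=r_0$. Suppose that $\|h^*-h_k\|\le r_k$ and $\Ecal(h_k)>\eps/2$. We claim that $\|h^*-h_{k+1}\|\le r_{k+1}$ with conditional probability at least $\beta/4$.

If $\|h^*-h_k\|\le r_k/2$, the choice $h_{k+1}=h_k$ works. Otherwise write $h^*-h_k=b+v^Tx$. Then $|b|\ge r_k/4$ or $|v|\ge r_k/4$. In the first case, put $e={\rm sign}(b)$. In the second case, Lemma~\ref{lem:band} gives $\hat w^Tv\ge\varrho|v|$ with probability at least $\beta$, and we put $e=\hat w^Tx$. In both cases $\|e\|=1$ and $\langle e,h^*-h_k\rangle\ge\alpha r_k$. Hence
\[
\|h^*-h_k-\alpha r_ke\|^2\le(1-\alpha^2)r_k^2=r_{k+1}^2 .
\]
The required move is chosen with probability $1/4$, which proves the claim.

If $\|h^*-h_J\|\le r_J$, then \eqref{eq:disagree}, (F2) and Chebyshev's inequality give
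\[
\Ecal(h_J)\le\Pr(|h^*|\le\sqrt{r_J})+\Pr(|h^*-h_J|\ge\sqrt{r_J})\le C\sqrt{r_J}\le\eps/2 .
\]
So each run contains an iterate with $\Ecal\le\eps/2$ with conditional probability at least $(\beta/4)^J$. The probability that all runs fail is at most $e^{-5}<0.01$.

Finally, $2\Ecal(h)=\bE|m(X)|-\bE\{Yd_h(X)\}$. By (F4), with probability at least $0.99$ all averages in Step 3 are within $\eps/2$ of their means. Selection then adds at most $\eps/2$ to the excess risk.
\end{proof}

The next lemma handles the contraction step.

\begin{lemma}\label{lem:contract}
Let $S\ne0$ have order $k$, and suppose that $|\langle S,w^{\otimes k}\rangle|\ge\rho^k\|S\|$ for a unit vector $w$ and some $0<\rho\le1$. Then contraction returns $\hat w$ with $w^T\hat w\ge\rho/16$ with probability at least $\exp(-Ck/\rho^2)$.
\end{lemma}

\begin{proof}
Call a nonzero tensor $S'$ of order $i$ \emph{aligned} if $|\langle S',w^{\otimes i}\rangle|\ge\rho^i\|S'\|$. Call it \emph{ready} if $\|S'(w,\cdot)\|\ge\rho\|S'\|/4$. An aligned tensor of order one is ready.

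Suppose that $S'$ is aligned but not ready, with $\|S'\|=1$. Write a standard normal vector as $g=tw+g_\perp$, with $g_\perp$ orthogonal to $w$. The event $t\ge4/\rho$ has probability at least $\exp(-C/\rho^2)$. Given such a $t$, symmetry of $g_\perp$ gives
\[
|\langle S'(g,\cdot),w^{\otimes(i-1)}\rangle|\ge t\rho^i
\]
with probability at least $1/2$. Since $\bE\|S'(g_\perp,\cdot)\|^2\le1$, we also have
\[
\|S'(g,\cdot)\|\le t\rho/4+2\le t\rho
\]
with probability at least $3/4$. When both hold, $S'(g,\cdot)$ is aligned.

Thus, with probability at least $\exp(-Ck/\rho^2)$, successive contractions reach a ready tensor. The independent index $l$ stops at the first such tensor with probability $1/k$.

Normalize this tensor. The last contraction gives a centered normal vector $V$ with $\bE|V|^2=1$ and $s^2=\Var(w^TV)\ge\rho^2/16$. We have $\Pr(|w^TV|\ge s/2)\ge0.6$ and $\Pr(|V|\le2)\ge3/4$. By symmetry, $w^TV/|V|\ge s/4\ge\rho/16$ with probability at least $1/6$.
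\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:lc}}
\begin{proof}
Let $f$ be one-sided along $w$. For a weight $W$ with values in $[0,1]$, define
\[
\Phi(W)=\max_{0\le j\le K}L^{-4j}\|S_j(fW)\| .
\]
By \eqref{eq:bessel}, $\Phi(W)\le1$. Since $a_1(x)=x-\bE X$, condition (ii) gives $\eta\le2|S_0(f)|+\|S_1(f)\|$. Hence $\Phi(1)\ge\eta/(3L^4)\ge e^{-3L}$.

\emph{Reweighting.} Suppose that $\Phi=\Phi(W)\ge e^{-3L}$ and that the maximum is not attained at zero. Let $j\ge1$ attain it, and put $Q=\langle S_j(fW),a_j\rangle/\|S_j(fW)\|$. Then $\bE(fWQ)=L^{4j}\Phi$ and $\|Q\|_2\le L^j$. By (F2) and the Cauchy--Schwarz inequality,
\[
\bE\big[|Q|\,\bI\{|Q|>(L^4/16)^j\}\big]\le L^je^{-L^2/2}\le L^{4j}\Phi/4 .
\]
On the event in Lemma~\ref{lem:plugin}, \eqref{eq:bessel} gives
\[
\bE|\hat Q-Q|\le\tau+\frac{2\tau L^j}{\|S_j(fW)\|}\le L^{4j}\Phi/4 .
\]
Therefore $\bE[fW\clip\{(16/L^4)^j\hat Q\}]\ge16^j\Phi/2\ge8\Phi$. Since $|\bE(fW)|\le\Phi$, the updated weight satisfies
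\[
\Phi(W')\ge\bE(fW')\ge(8\Phi-\Phi)/2\ge3\Phi .
\]
There can be at most $3L$ such updates. The search draws the required index at each update, obtains accurate estimates, and stops at the right time with probability at least $(3L+1)^{-1}(2K)^{-3L}$. On this event $\lambda=|\bE(fW)|$ satisfies
\begin{equation}\label{eq:dominant}
\lambda\ge e^{-3L},\qquad\|S_j(fW)\|\le\lambda L^{4j}\quad(1\le j\le K).
\end{equation}

\emph{An aligned tensor.} Condition (i) is unchanged if $(f,w)$ is replaced by $(-f,-w)$. So we may suppose that $\bE(fW)>0$ when bounding absolute inner products with powers of $w$. Let $U=w^TX$.

If $\Pr(U\le-L^2-1)\ge\exp(-L^8)$, apply Lemma~\ref{lem:long} to $F=f(X)W(X)$. Together with \eqref{eq:dominant}, it gives $1\le j\le K$ with
\[
|\langle S_j(fW),w^{\otimes j}\rangle|\ge\lambda L^{-37j}\ge L^{-41j}\|S_j(fW)\| .
\]
Otherwise, Lemma~\ref{lem:short} gives $L\le j\le K$ with
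\[
|\langle D_j,w^{\otimes(j+1)}\rangle|\ge(4L^5)^{-j}\ge L^{-7j}\|D_j\| .
\]
Here we used $\|D_j\|\le\sqrt{3p}\,L^j\le(2L)^j$, which holds because $j\ge L\ge\log p$.

In both cases the inner product has absolute value at least $\exp(-L^{19})$, which exceeds $2\tau$. The search selects this tensor and estimates it within $\tau$ with probability at least $1/(4K)$. The estimate then satisfies the hypothesis of Lemma~\ref{lem:contract} with $\rho=L^{-42}$.

The overall probability of success is at least
\[
(3L+1)^{-1}(2K)^{-3L}(4K)^{-1}\exp\{-C(K+1)L^{84}\}\ge\exp(-L^{103}).
\]
The weight is a product of at most $3L$ factors, each formed from a clipped polynomial, so the cost follows from Lemma~\ref{lem:plugin}.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{prop:gauss}}
\begin{proof}
Let $G$ and $Z$ be independent $N(0,I)$ vectors. Put $F(x)=\bE f(x/2+\sqrt3Z/2)$. This smoothing multiplies the Hermite coefficient $f_\nu$ by $2^{-|\nu|}$.

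There are at most $(p+1)^K$ indices with $|\nu|\le K$, and bands have VC dimension $O(p)$. By (F4) and Markov's inequality, with probability at least $0.99$, uniformly over bands,
\[
\|\hat F-F\|_2\le2^{-K}+C(p+1)^K\sqrt{p/n}\le2^{1-K},
\]
provided the sample size $n$ is at least $(2p)^{C\ell}$. Fix such a sample, and let $f$ be one-sided along $w$.

By (ii), $\|F\|_2\ge\eta/2$. Hence $\bE(\sigma F)_+^2\ge\eta^2/8$ for one sign $\sigma$, which is drawn with probability $1/2$. Replacing $(f,w)$ by $(\sigma f,\sigma w)$, we may take $\sigma=1$. Let $H=(F-\eta^2/16)_+$. Since $|F|\le1$, we have $0\le H\le1$ and $\bE H\ge\eta^2/16$. Also $\|\hat H-H\|_2\le2^{1-K}$.

By (i), $F(x)\le\Pr(w^Tx/2+\sqrt3\,w^TZ/2\ge-B)$. We can therefore choose $B_1$, with $\sqrt\ell\le B_1\le C\sqrt\ell$, such that
\[
H(x)=0\ \text{ when }w^Tx<-B_1,\qquad
\bE\{H(X)\bI(|w^TX|\le B_1)\}\ge\eta^2/32 .
\]

Represent $X$ as $(G+Z)/\sqrt2$, and define
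\[
q(G)=\bE\{H(X)\mid G\},\qquad u(G)=\bE\{ZH(X)\mid G\},\qquad E=\{w^TG\le-3B_1\}.
\]
Given $X$, the variable $w^TG$ is $N(w^TX/\sqrt2,1/2)$. So $\Pr(E\mid X)\ge e^{-C\ell}$ whenever $|w^TX|\le B_1$. It follows that $\bE\{q(G)\bI_E\}\ge2\beta_0$ for some $\beta_0=e^{-C\ell}$. Since $q\le1$, the event $E'=E\cap\{q(G)\ge\beta_0\}$ has probability at least $\beta_0$.

On $E$, the condition $H(X)>0$ forces $w^TZ=\sqrt2\,w^TX-w^TG\ge B_1$. Thus $w^Tu\ge B_1q$. On the other hand, for a unit vector $e$ and $t>0$, Jensen's inequality gives
\[
\exp(t\,e^Tu/q)\le q^{-1}\bE\{H(X)\exp(t\,e^TZ)\mid G\}\le q^{-1}\exp(t^2/2).
\]
Optimizing over $t$ and $e$ gives $|u|\le q\{2\log(1/q)\}^{1/2}$. On $E'$ we conclude that
\[
\frac{w^Tu}{|u|}\ge\frac{B_1}{\{2\log(1/\beta_0)\}^{1/2}}\ge c_2,\qquad|u|\ge B_1\beta_0\ge\beta_0/2,
\]
for an absolute constant $c_2\in(0,1)$.

By Bessel's inequality and the variance of a Monte Carlo average,
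\[
\bE|\hat u-u(G)|^2\le2\|\hat H-H\|_2^2+2p/N .
\]
The constants $\beta_0$ and $c_2$ do not depend on $C'$. For $C'$ large, we therefore have $|\hat u-u|\le c_2\beta_0/8$ outside an event of probability $\beta_0/2$. On the rest of $E'$, $w^T\hat u/|\hat u|\ge c_2/2$. The search has quality $(c_2/2,\beta_0/4)$. Its cost is polynomial in $n$, $N$ and $(p+1)^K$.
\end{proof}

\noindent\textbf{Proof of Theorems \ref{thm:lc} and \ref{thm:gauss}}
\begin{proof}
By \eqref{eq:dr}, $m=\kappa\delta/2$. It suffices to attain $\Ecal\le\eps$ and then replace $\eps$ by $\kappa\eps/2$.

Affine changes of coordinates preserve log-concavity and \eqref{eq:model}. In isotropic coordinates, (F2) bounds the fourth moments by a constant. The sample mean and covariance of $n_0$ subjects thus have mean squared errors at most $Cp^2/n_0$ in those coordinates. With $n_0=Cp^2$, the whitened covariates are standardized with probability at least $0.99$.

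For Theorem~\ref{thm:lc}, combine Propositions~\ref{prop:loop} and \ref{prop:lc}. We have $J\le L^{86}$. There are at most $\exp(L^{190})$ runs, and each uses at most $\exp(L^C)$ subjects and operations.

For Theorem~\ref{thm:gauss}, first let $X\sim N(0,I)$ and combine Propositions~\ref{prop:loop} and \ref{prop:gauss}. Now $J\le C\ell$, and there are at most $\exp(C\ell^2)$ runs. They share one sample. The total number of subjects is $n_1\le(2p)^{C\ell}$, and the total cost is at most $(2p)^{C\ell}\exp(C\ell^2)\le(p/\eps)^{C\ell}$. The probability of success is at least $0.97$.

For a general Gaussian law, take $n_0=C(pn_1/\eps)^2$. By the formula for the Gaussian Kullback--Leibler divergence and Pinsker's inequality, with probability at least $0.99$ the whitened law is within total variation distance $\eps/(100n_1)$ of $N(0,I)$. Replace it by $N(0,I)$, keeping the conditional law of $Y$. This changes the probability of any event by at most $0.01$, and it changes each excess risk by at most $\eps/100$. Halving $\eps$ completes the proof.
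\end{proof}

\noindent\textbf{Proof of Corollary \ref{cor:robust}}
\begin{proof}
Choose a nonzero affine $h^*$ with regret at most $\xi$, and put $\delta'=\delta\,\bI(\delta h^*\ge0)$. Then $\delta'$ satisfies \eqref{eq:model}, and $\bE|\delta-\delta'|\le\xi$. By \eqref{eq:dr} and the Cauchy--Schwarz inequality, $\bE|\bE(\Gamma\mid X)-\delta(X)|\le\xi$.

Consider the law of $(X,Y)$ in which $Y$ has conditional mean $\kappa\delta'/2$. Its total variation distance from the actual law is $\frac12\bE|m-\kappa\delta'/2|\le\xi/4$. The two $n$-subject laws therefore differ by less than $0.1$. The theorems apply to the new law, so with probability at least $0.8$ the regret under $\delta'$ is at most $\eps$. The regret under $\delta$ exceeds it by at most $\xi$.
\end{proof}

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=1pt\parsep=0pt}
\item Athey, S. and Wager, S. (2021). Policy learning with observational data. \emph{Econometrica}, 89, 133--161.
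\item Awasthi, P., Balcan, M.-F., Haghtalab, N. and Urner, R. (2015). Efficient learning of linear separators under bounded noise. \emph{COLT}.
\item Awasthi, P., Balcan, M.-F. and Long, P. M. (2017). The power of localization for efficiently learning linear separators with noise. \emph{Journal of the ACM}, 63.
\item Barak, B., Kelner, J. A. and Steurer, D. (2015). Dictionary learning and tensor decomposition via the sum-of-squares method. \emph{STOC}.
\item Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\bR^n$. \emph{Mathematical Research Letters}, 8, 233--248.
\item Diakonikolas, I., Gouleakis, T. and Tzamos, C. (2019). Distribution-independent PAC learning of halfspaces with Massart noise. \emph{NeurIPS}.
\item Diakonikolas, I. and Kane, D. M. (2022). Near-optimal statistical query hardness of learning halfspaces with Massart noise. \emph{COLT}.
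\item Diakonikolas, I., Kane, D. M., Kontonis, V., Tzamos, C. and Zarifis, N. (2021). Efficiently learning halfspaces with Tsybakov noise. \emph{STOC}.
\item Diakonikolas, I., Kane, D. M., Kontonis, V., Tzamos, C. and Zarifis, N. (2022). Learning general halfspaces with general Massart noise under the Gaussian distribution. \emph{STOC}.
\item Diakonikolas, I., Kontonis, V., Tzamos, C. and Zarifis, N. (2020a). Learning halfspaces with Massart noise under structured distributions. \emph{COLT}.
\item Diakonikolas, I., Kontonis, V., Tzamos, C. and Zarifis, N. (2020b). Learning halfspaces with Tsybakov noise. arXiv preprint.
\item Hille, E., Szeg\H{o}, G. and Tamarkin, J. D. (1937). On some generalizations of a theorem of A. Markoff. \emph{Duke Mathematical Journal}, 3, 729--739.
\item Kalai, A. T., Klivans, A. R., Mansour, Y. and Servedio, R. A. (2008). Agnostically learning halfspaces. \emph{SIAM Journal on Computing}, 37, 1777--1805.
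\item Kitagawa, T. and Tetenov, A. (2018). Who should be treated? Empirical welfare maximization methods for treatment choice. \emph{Econometrica}, 86, 591--616.
\item Klartag, B. (2023). Logarithmic bounds for isoperimetry and slices of convex sets. \emph{Ars Inveniendi Analytica}.
\item Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. \emph{STOC}.
\item Manski, C. F. (1975). Maximum score estimation of the stochastic utility model of choice. \emph{Journal of Econometrics}, 3, 205--228.
\item Marcinkiewicz, J. (1939). Sur une propri\'et\'e de la loi de Gauss. \emph{Mathematische Zeitschrift}, 44, 612--618.
\item Nazarov, F., Sodin, M. and Volberg, A. (2003). The geometric Kannan--Lov\'asz--Simonovits lemma, dimension-free estimates for the distribution of the values of polynomials, and the distribution of the zeros of random analytic functions. \emph{St.\ Petersburg Mathematical Journal}, 14, 351--366.
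\item Qian, M. and Murphy, S. A. (2011). Performance guarantees for individualized treatment rules. \emph{Annals of Statistics}, 39, 1180--1210.
\item van der Vaart, A. W. and Wellner, J. A. (1996). \emph{Weak Convergence and Empirical Processes}. Springer.
\item Wang, Z. (2026). A general theory of outcome weighted learning for individualized treatment rules. arXiv:2603.10204.
\item Zhang, B., Tsiatis, A. A., Laber, E. B. and Davidian, M. (2012). A robust method for estimating optimal treatment regimes. \emph{Biometrics}, 68, 1010--1018.
\item Zhao, Y., Zeng, D., Rush, A. J. and Kosorok, M. R. (2012). Estimating individualized treatment rules using outcome weighted learning. \emph{Journal of the American Statistical Association}, 107, 1106--1118.
\item Zhou, X. and Kosorok, M. R. (2017). Augmented outcome-weighted learning for optimal treatment regimes. arXiv preprint.
\item Zhou, X., Mayer-Hamblett, N., Khan, U. and Kosorok, M. R. (2017). Residual weighted learning for estimating individualized treatment rules. \emph{Journal of the American Statistical Association}, 112, 169--187.
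\end{list}

\end{document}
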